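\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}[subsubsection]{Example}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fC}{\mathfrak C}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Tor}{\operatorname{Tor}}
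\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\numberwithin{equation}{section}

\begin{document}
\setcounter{tocdepth}{1}
\title{Hecke operators on unitary Rapoport--Zink spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cN$ be the unitary Rapoport--Zink space of signature $(1,n-1)$ and hyperspecial level attached to the unramified quadratic extension of $\QQ_p$, with $p$ odd. We prove, for every $n$, that the atomic Hecke operators on the rational $K$-theory with supports of $\cN$ commute. This is the commutativity conjecture of Li, Rapoport and Zhang over $\QQ_p$. The main step is to find generators for the Chow groups, in all dimensions, of the stack of isogenies between truncated unitary Barsotti--Tate groups in characteristic $p$. We obtain actions of the spherical Hecke algebra at $p$ on the $K$-theory of (1) the Rapoport--Zink space and (2) the smooth integral model of the corresponding Shimura variety.
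\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
Let $p$ be an odd prime and $F$ the unramified quadratic extension of $\QQ_p$, with ring of integers $O$ and residue field $k$. Fix $n\ge2$. For an even integer $0\le t\le n$, let $\cN^{[t]}$ be the Rapoport--Zink space over $\breve O=W(\bar k)$ which classifies $p$-divisible groups of height $2n$ with the following structures: an $O$-action of signature $(1,n-1)$, a compatible polarization whose kernel is killed by $p$ and has order $p^{2t}$, and a quasi-isogeny modulo $p$ to a fixed supersingular object, preserving the action and the polarization. Write $\cN=\cN^{[0]}$. The isogenies from an object of $\cN^{[t]}$ to an object of $\cN$ which respect all these structures are classified by a space $\cN^{[0,t]}$. We get a diagram of regular formal schemes and projective morphisms
$$\cN\xleftarrow{\ \pi_0\ }\cN^{[0,t]}\xrightarrow{\ \pi_t\ }\cN^{[t]}.$$

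For a closed formal subscheme $Z\subset\cN$, let $K^Z(\cN)$ be the Grothendieck group, tensored with $\QQ$, of coherent sheaves locally killed by a power of the ideal of $Z$. Li, Rapoport and Zhang \cite{LRZ} define the \emph{atomic Hecke operators}
\begin{equation}\label{atomic}
\TT_t=\pi_{0*}\pi_t^*\pi_{t*}\pi_0^*:K^Z(\cN)\longrightarrow K^{\cT_t(Z)}(\cN),
\end{equation}
where the functors are derived and $\cT_t(Z)=\pi_0\pi_t^{-1}\pi_t\pi_0^{-1}(Z)$. The corresponding elements $\phi_t$, $2\le t\le n$, freely generate the spherical Hecke algebra $\mathcal H$ of the unramified unitary group as a commutative $\QQ$-algebra \cite[\S4]{LRZ}. The \emph{commutativity conjecture} \cite[\S5]{LRZ} asserts that the $\TT_t$ commute with each other. It is vacuous for $n\le3$.

Without this conjecture, a general element of $\mathcal H$ has no well-defined operator. It is therefore a hypothesis in the formulation of the arithmetic fundamental lemma for the spherical Hecke algebra \cite{LRZ}, and in the Hecke algebra form of Howard's conjectural arithmetic Siegel--Weil formula \cite{Ho}.

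Two arguments are known for statements of this kind. When the correspondences are finite and flat, as in the linear case studied by Q.~Li and Mihatsch (see the introduction of \cite{LRZ}), one passes to the generic fiber. For cycles on moduli of shtukas, Yun and Zhang \cite{YZ} use a dimension estimate. Here the maps are not flat. A dimension estimate is available from the work of B\"ultel--Wedhorn \cite{BW} and Koskivirta \cite{Ko} on congruence relations, but it controls only the leading term of a class in $K$-theory. The difficulty lies in the terms of lower dimension on the special fiber. (The commutativity problem of Fakhruddin and Pilloni \cite{FP}, for coherent cohomology, is a different one.)

\subsection{The commutativity theorem}

\begin{theorem}[cf.\ Theorem \ref{RZtheorem}]\label{main}
For all even $0\le t,t'\le n$ and every closed formal subscheme $Z\subset\cN$, the formal subschemes $\cT_t\cT_{t'}(Z)$ and $\cT_{t'}\cT_t(Z)$ have the same support, and
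$$\TT_t\TT_{t'}=\TT_{t'}\TT_t:K^Z(\cN)\longrightarrow K^{\cT_t\cT_{t'}(Z)}(\cN).$$
\end{theorem}

The conjecture is stated in \cite{LRZ} over any finite extension of $\QQ_p$. We prove it only over $\QQ_p$. Other base fields would require versions of \S\ref{ssDieudonne} and Lemma \ref{smooth} for strict formal modules, which we do not develop.

\subsection{Cycles in characteristic $p$}
Let $\fI_k^{\le\lambda}$ be the stack over $k$ of truncated unitary Barsotti--Tate groups of a large level, with a quasi-isogeny whose elementary divisors are bounded by $\lambda$. The Lie algebras of the source and the target have distinguished summands of rank one. Let $\ell,\ell'$ be their first Chern classes.

\begin{theorem}[cf.\ Theorem \ref{generation}]\label{introgeneration}
The rational Chow group of $\fI_k^{\le\lambda}$ is generated, as a module over $\QQ[\ell,\ell']$, by the classes of the irreducible components.
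\end{theorem}

Theorem \ref{main} is deduced as follows. We work on a Shimura variety, where Riemann--Roch turns the kernel of $\TT_t$ into the sum of a horizontal cycle $T$ and a class $z$ on the special fiber. The product of two classes supported on the special fiber is zero, so the issue is whether the specialization of one $T$ commutes with another $z$. We show that $z$ comes from the truncated stack. By Theorem \ref{introgeneration} it is then enough to treat $\ell$ and the irreducible components. The first is handled by the generic fiber, and the second by Gelfand's trick.

Truncated stacks of isogenies, in the language of local shtukas, were studied by Xiao and Zhu \cite{XZ}. Our use of Frobenius to eliminate Chern classes follows the computation of the Chow rings of $G$-zips and of truncated Barsotti--Tate groups by Brokemper \cite{Br} and Wedhorn--Ziegler \cite{WZ}. The facts on top-dimensional cycles in Section \ref{sectop} are close to those of \cite{BW,Ko}; we prove them in the form that we need.

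\subsection{Hecke actions}
Theorem \ref{main} gives an action of $\mathcal H$ on $K$-theory with supports (Corollary \ref{RZaction}), and so removes the hypothesis mentioned above from the statements of \cite{LRZ,Ho} over $\QQ_p$. We also obtain a ring homomorphism from $\mathcal H$ to the $K$-theoretic correspondences on the integral model of the Shimura variety, which extends the classical one on the generic fiber (Corollary \ref{global}).

\subsection{Assumptions and notation}
Put $d=n-1$. The subscripts $F$ and $k$ denote generic and special fibers. We write $G(Y)$ for the Grothendieck group of coherent sheaves and $\CH(Y)$ for the Chow group, \emph{both with rational coefficients}. They depend only on $Y_{\rm red}$. Intersection theory over $O$ is that of \cite[Chapter 20]{Fu}. All stacks are quotients by linear groups. Their Chow groups are defined, in each degree, as those of a large open subscheme of a vector bundle over the stack \cite{EG}. Two closed formal subschemes have the \emph{same support} if their ideals have locally the same radical. The letter $\sigma$ denotes the $p$-th power Frobenius.

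\part{Local classes}

\section{Moduli spaces and invariants}

\subsection{Shimura varieties}\label{ssmodels}
Choose an imaginary quadratic field $E$ with $E_p=F$. Let $Q_t$ be the moduli scheme over $O$ of abelian schemes $B$ of dimension $n$ with an $O_E$-action of signature $(1,n-1)$, a compatible polarization $\xi_B$ whose kernel lies in $B[p]$ and has order $p^{2t}$, and a basis of $B[4]$. Put $S=Q_0$, with universal abelian scheme $A$. Let $\cL$ be the rank one summand of $\operatorname{Lie}A$ on which $O_E$ acts through the structure map.

Let $P_t$ classify the isogenies $B\to A$ respecting all structures, with projections $\pi_0:P_t\to S$ and $\pi_t:P_t\to Q_t$. The three schemes are quasi-projective and flat of relative dimension $d$ over $O$. The scheme $S$ is smooth, and $P_t,Q_t$ are regular: their local models are the semistable ones attached to $\GL_n$ and the coweight $(1,0,\dots,0)$, see \cite{RZ,Go}. The maps $\pi_0,\pi_t$ are projective, and finite \'etale over $F$.

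Call a finite locally free $O$-stable subgroup \emph{balanced} if dividing by it preserves the signature. This is an open and closed condition, automatic in characteristic zero. In characteristic $p$ it says that the two $O$-eigenspaces of the Dieudonn\'e module of the subgroup have the same length. Over $S$, the scheme $P_t$ classifies the balanced isotropic subgroups $H\subset A[p]$ of order $p^t$, with
\begin{equation}\label{kerpol}
B=A/H^\perp,\qquad \ker\xi_B=p^{-1}H/H^\perp,
\end{equation}
where $H^\perp$ is taken in $A[p]$. Over $Q_t$, it classifies the balanced Lagrangian subgroups of $\ker\xi_B$.

\subsection{Isogenies and their truncations}
Let $I_N$ classify the quasi-isogenies $\varphi:A\dashrightarrow A'$ between points of $S$ which respect all structures and for which $p^N\varphi$ is an isogeny. It has two projective maps $p_1,p_2$ to $S$. Through $p_1$ it classifies the balanced Lagrangian subgroups $D=\ker(p^N\varphi)$ of $A[p^{2N}]$. We have closed immersions $I_N\subset I_{N+1}$, composition maps $I_N\times_SI_{N'}\to I_{N+N'}$, and the transposition $\varphi\mapsto\varphi^{-1}$.

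For $m\ge2$, let $\fB_m$ be the stack over $O$ of truncated Barsotti--Tate groups $X$ of level $m$ and height $2n$, with an $O$-action and a compatible perfect alternating pairing, of signature $(1,n-1)$ at the points of characteristic $p$. Choosing a basis of the Hopf algebra presents $\fB_m$ as the quotient of a quasi-affine $O$-scheme of finite type by a general linear group. Its generic fiber is a gerbe with finite stabilizer.

For $m\ge2N$, let $\fI_{N,m}\to\fB_m$ classify the balanced Lagrangian subgroups $D\subset X[p^{2N}]$. Then
\begin{equation}\label{basechange}
I_N=S\times_{\fB_m}\fI_{N,m}.
\end{equation}
The second projection survives with a loss of level, as the map $\fI_{N,m+2N}\to\fB_m$ sending $(X,D)$ to $p^{-m}D/D$. We always take $m$ large with respect to $N$, and often write just $\fI$. The line bundles $p_1^*\cL$ and $p_2^*\cL$ will be denoted by $\cL$ and $\cL'$, and their first Chern classes by $\ell$ and $\ell'$. On the special fiber they are defined on $\fI_k$.

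\subsection{Dieudonn\'e modules}\label{ssDieudonne}
Let $R$ be a perfect $k$-algebra. By a theorem of Gabber \cite[\S6]{La}, finite locally free commutative group schemes of $p$-power order over $R$ are equivalent to finitely presented $W(R)$-modules of projective dimension at most one, killed by a power of $p$, with the usual operators $\mathsf F,\mathsf V$. The equivalence is exact and compatible with duality, and there is a similar one for $p$-divisible groups. We use the covariant version.

Let $\mathbb D=\mathbb D_0\oplus\mathbb D_1$ be the module of a point of $\fB_m(R)$, graded by the $O$-action so that $\cL=\mathbb D_0/\mathsf V\mathbb D_1$. Put $M=(\sigma^{-1})^*\mathbb D_1$ and $M_+=\mathbb D_0$. The operators $\mathsf V,\mathsf F$ and the pairing give linear maps
$$a:M\to M_+,\qquad b:M_+\to M,\qquad \theta:M_+\xrightarrow{\sim}M^\dagger:=(\sigma^*M)^\vee,$$
with $ab=ba=p$ and $\operatorname{coker}a=\cL$. The other components of $\mathsf F$ and $\mathsf V$ are adjoint to these. Hence the point is equivalent to the data $(M,M_+,a,b,\theta)$.

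Zariski locally there are bases in which $a=\operatorname{diag}(p,1,\dots,1)$ and $b=\operatorname{diag}(1,p,\dots,p)$. The data are then the reductions modulo $p^m$ of $W(R)$-lattices $L\subset L_+$ of rank $n$, with $L_+/L=\cL$, and of an isomorphism $\theta:L_+\simeq L^\dagger$. In particular, every $\bar k$-point of $\fB_m$ is the truncation of a $p$-divisible group with the same structures.

A point of $\fI(R)$ adds to this a second pair of lattices $L'\subset L'_+$ in $L[1/p]$, with
$$p^NL\subset L'\subset p^{-N}L,\qquad L'_+/L'=\cL',\qquad \theta(L'_+)=L'^\dagger.$$
It is recorded by the submodules $M'=p^NL'/p^mL$ and $M'_+=p^NL'_+/p^mL_+$. We will use the language of lattices freely. For $m$ large, all subquotients considered below depend only on the truncated data.

\begin{lemma}\label{smooth}
The stack $\fB_m$ is smooth of relative dimension $0$ over $O$. The maps $S\to\fB_m$ and $\fB_{m+1}\to\fB_m$ are smooth.
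\end{lemma}

\begin{proof}
This is due to Grothendieck \cite[Th\'eor\`eme 4.4]{Il} and, with additional structure, to Wedhorn \cite{We}. We recall how to pass from one to the other. There is nothing to prove over $F$.

Let $R\to R_0$ be a small extension of Artin local $\breve O$-algebras with residue field $\bar k$. Let $X_0$ be a $p$-divisible group with our structures over $R_0$, and $Y\in\fB_m(R)$ a lift of $X_0[p^m]$. Consider the pairs consisting of a lift $X$ of $X_0$ and an isomorphism of lifts $X[p^m]\simeq Y$, ignoring the structures. By Grothendieck's theorem they form a non-empty torsor under a $\bar k$-vector space. The roots of unity in $O$ and the duality given by the polarizations generate an affine action on this torsor of a group of order $2(p^2-1)$. That order is prime to $p$, so there is a fixed point. A fixed point is a lift of $X_0$ with all its structures, with truncation $Y$.

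Thus the deformation space of any $p$-divisible group with our structures over $\bar k$, which is formally smooth over $\breve O$, is formally smooth over every $\fB_m$. The lemma follows from this, from \S\ref{ssDieudonne} and from the Serre--Tate theorem.
\end{proof}

\subsection{The invariants of an isogeny}
A \emph{type} is a non-increasing sequence $\lambda\in\ZZ^n$ which equals $-\lambda$ up to order. Types are ordered by dominance. In characteristic zero, the type of $\varphi$ is the relative position of the two Tate modules, which are self-dual hermitian $O$-lattices. By the Cartan decomposition, the types index the components of $\fI_F$. In characteristic $p$ there is a second invariant.

\begin{lemma}\label{normalform}
At a geometric point of $\fI_k$ there are a type $\lambda$, a basis $e_1,\dots,e_n$ of $L$ and indices $i,j$ such that
\begin{equation}\label{standard}
L'=\bigoplus_r Wp^{\lambda_r}e_r,\qquad L_+=L+Wp^{-1}e_i,\qquad L'_+=L'+Wp^{\lambda_j-1}e_j.
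\end{equation}
Either $i=j$, or $\lambda_j=\lambda_i+1$.
\end{lemma}

\begin{proof}
Two lattice chains lie in a common apartment. This gives (\ref{standard}) for some non-increasing $\lambda\in\ZZ^n$. The relative position of $(L_+,L'_+)$ is obtained from $\lambda$ by adding $1$ to $\lambda_i$ and subtracting $1$ from $\lambda_j$. Because of $\theta$, it is also a permutation of $-\lambda$. If $i\ne j$, comparing sums of squares gives $\lambda_j=\lambda_i+1$. In both cases this relative position is a permutation of $\lambda$, so $\lambda$ is a type.
\end{proof}

We call $\lambda$ the type and $h=\frac12(\lambda_i+\lambda_j)$ the \emph{index} of the point. We will see in (\ref{nonvanishing}) that $h$ does not depend on the basis.

In either characteristic, $D[p^s]$ has order $p^{2\sum_r\min(s,N+\lambda_r)}$. By semicontinuity, the points of type at most $\lambda$ form closed subsets $\fI^{\le\lambda}$ and $I^{\le\lambda}$, which do not depend on $N\ge\lambda_1$. The points of type exactly $\lambda$ form open subsets $\fI^\lambda$ and $I^\lambda$ of these. Composition maps $I^{\le\lambda}\times_SI^{\le\lambda'}$ into $I^{\le\lambda+\lambda'}$.

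\section{Kernels of Hecke operators}

\subsection{Products of correspondences}\label{ssproducts}
A \emph{correspondence} is a scheme $Y$ with two projective $O$-morphisms $p_1,p_2:Y\to S$. For two correspondences, form $Y\times_SY'$ using $p_2$ on $Y$ and $p_1$ on $Y'$. There are associative products with values in $G(Y\times_SY')$ and $\CH(Y\times_SY')$:
$$\cK*\cK'=\sum_s(-1)^s\Tor_s^S(\cK,\cK'),\qquad \alpha*\beta=\delta^!(\alpha\times_O\beta),$$
where $\delta$ is the diagonal of $S$. There are similar products over $k$ and over $F$. For classes on the $I^{\le\lambda}$ we always push the product forward to $I^{\le\lambda+\lambda'}$.

Let $\iota$ be the inclusion of the special fiber, and $\bar\alpha=\iota^!\alpha$ the specialization of $\alpha$. The special fiber is a principal divisor, so $\iota^!\iota_*=0$. The exterior product over $O$ of two integral subschemes is their fiber product if one of them is flat, and zero otherwise \cite[\S20.2]{Fu}. Therefore
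\begin{equation}\label{vertical}
\alpha*\iota_*z=\iota_*(\bar\alpha*z),\qquad \iota_*z*\alpha=\iota_*(z*\bar\alpha),\qquad \iota_*z*\iota_*z'=0.
\end{equation}

Let $\tau:G(Y)\to\CH(Y)$ be the Riemann--Roch isomorphism \cite[\S\S18.3, 20.1]{Fu}. It commutes with projective push-forward. It commutes with refined Gysin maps of local complete intersection morphisms up to the Todd class of the virtual tangent bundle. It also commutes with exterior products. (Over $O$, embed $Y'$ in a smooth scheme and resolve $\cK'$ by vector bundles. The assertion is then the compatibility of localized Chern characters with flat pull-back and with specialization.) Put
$$v(\cK)=\td(p_1^*T_S)^{-1}\cap\tau(\cK).$$
The normal bundle of $\delta$ is $T_S$, so these properties give
\begin{equation}\label{multiplicative}
v(\cK*\cK')=v(\cK)*v(\cK').
\end{equation}

\subsection{Classes coming from the truncated stack}

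\begin{definition}
A Chow class on $I^{\le\lambda}$, or on $I_k^{\le\lambda}$, is \emph{local} if it is the pull-back of a class on $\fI^{\le\lambda}$, respectively $\fI_k^{\le\lambda}$, for some level $m$.
\end{definition}

These are smooth pull-backs, by (\ref{basechange}) and Lemma \ref{smooth}, and $m$ can always be increased. The rational Chow group of $\fI_F$ is spanned by the classes of its components, because they are gerbes with finite stabilizers. By the localization sequence, every local class on $I^{\le\lambda}$ has the form
\begin{equation}\label{decomposition}
T+\iota_*z,
\end{equation}
where $T$ is a linear combination of the closures of the $I_F^\nu$, $\nu\le\lambda$, and $z$ is a local class on $I_k^{\le\lambda}$. The specialization $\bar T$ is local as well.

\begin{lemma}\label{productlocal}
The product of two local classes on the special fiber is local.
\end{lemma}

\begin{proof}
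Work over $k$, and write $\fB_m=[U/\GL_r]$ with $U$ smooth. The equivariant Gysin map for the diagonal of $U$ multiplies a class on $\fI_{N,m+2N}$ and a class on $\fI_{N',m}$ to give a class on
$$\mathfrak Y=\fI_{N,m+2N}\times_{\fB_m}\fI_{N',m}.$$
By (\ref{basechange}) we have $I_N\times_SI_{N'}=S\times_{\fB_{m+2N}}\mathfrak Y$. Gysin maps are functorial and commute with smooth pull-back, so this class pulls back to the product of the two pull-backs. Finally, composition is a projective morphism $\mathfrak Y\to\fI_{N+N',m+2N}$ over $\fB_{m+2N}$, and push-forward commutes with flat base change.
\end{proof}

\subsection{The atomic kernels}
Put $Y_t=P_t\times_{Q_t}P_t$, with projections $q_1,q_2$ to $P_t$. It classifies the diagrams $A\leftarrow B\to A'$. Equivalently, it classifies the points $(A,D)$ of $I_1$ together with a subgroup $H$ as in (\ref{kerpol}) such that $H^\perp\subset D$. The order of $D[p]$ is then at least $p^{2n-t}$. Hence $Y_t$ maps to $I^{\le\omega_t}$, where
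$$\omega_t=(1^{t/2},0^{n-t},(-1)^{t/2}).$$
Let $\cK_t\in G(I^{\le\omega_t})$ be the push-forward of $\sum_s(-1)^s\Tor_s^{Q_t}(\mathcal O_{P_t},\mathcal O_{P_t})$.

\begin{proposition}\label{kernellocal}
The class $v(\cK_t)$ is local.
\end{proposition}

\begin{proof}
Chow classes extend from open substacks, so we may replace each $\fB_m$ by the open image of $S$. The schemes $P_t$ and $Y_t$ are the base changes to $S$ of the stacks $\mathfrak P_m$ and $\mathfrak Y_m$ over $\fB_m$ which classify $H$ and $(H,D)$. The maps $q_1,q_2$ lie over maps $\mathfrak Y_{m+2}\to\mathfrak P_m$.

Factor $\pi_t$ as $P_t\hookrightarrow\Gr\to Q_t$, where $\Gr$ is the Grassmannian of rank $p^t$ quotients of the Hopf algebra of $\ker\xi_B$. Both schemes are regular, so the embedding is regular. Let $\mathsf N$ be its normal bundle. The sequence
$$0\to\mathsf N^\vee\to\Omega_{\Gr/Q_t}|_{P_t}\to\Omega_{P_t/Q_t}\to0$$
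is exact on the left, because the first map is a map of vector bundles on a flat $O$-scheme and is an isomorphism over $F$. By (\ref{kerpol}), the group $\ker\xi_B$, with its pairing and its Lagrangian subgroup, is defined over $\mathfrak P_m$. So is the second map of the sequence, since relative differentials commute with base change. As $P_t\to\mathfrak P_m$ is faithfully flat, $\mathsf N$ descends to a vector bundle on $\mathfrak P_m$. Hence the virtual tangent bundle $T_{\pi_t}$ descends too. The same argument, with the Hopf algebra of $A[p]$, applies to $T_{\pi_0}$.

By Riemann--Roch and the formula for a Gysin map in terms of Segre classes \cite[Proposition 6.1]{Fu}, the class $v(\cK_t)$ is the push-forward of
$$\td(q_1^*T_{\pi_0})\,\td(q_2^*T_{\pi_t})\cap\bigl\{c(q_2^*\mathsf N)\cap s(Y_t,P_t\times_{Q_t}\Gr)\bigr\}_d.$$
Here the subscript selects the part of relative dimension $d$ over $O$. The embedding $Y_t\subset P_t\times_{Q_t}\Gr$ is the smooth base change of an embedding of $\mathfrak Y_{m+2}$ in a Grassmann bundle over $\mathfrak P_{m+2}$. Segre classes commute with flat pull-back. Thus the displayed class comes from $\mathfrak Y_{m+2}$, and its push-forward is local.
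\end{proof}

\part{The special fiber}

\section{Strata and their Chow groups}

\subsection{The stratification}
Fix a type $\lambda$. Over a perfect ring, two lattices in constant relative position have an adapted basis Zariski locally (see \cite[Lemma 1.5]{Zh} or \cite[Lemma 7.3]{BS}). On the perfection of $\fI_k^\lambda$ this applies to $(L,L')$ and to $(L_+,L'_+)$, both of which are in relative position $\lambda$. It follows that for $c\in\ZZ$ the quotient
$$\cL_c=(L_+\cap p^{-c}L'_+)/(L\cap p^{-c}L')$$
is a line bundle. Inclusion and multiplication by $p^c$ give maps $u_c:\cL_c\to\cL$ and $u'_c:\cL_c\to\cL'$. From (\ref{standard}) we read off that, at a point of index $h$,
\begin{equation}\label{nonvanishing}
u_c\ne0\iff h\le c,\qquad u'_c\ne0\iff h\ge c.
\end{equation}
So for integral $c$ the conditions $h\le c$ and $h\ge c$ are open. Let $\fC_{\lambda,h}\subset\fI_k^\lambda$ be the reduced locus of index $h$. It is open if $h\in\ZZ$, and closed otherwise.

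\begin{lemma}\label{closure}
For $c\in\ZZ$, the stratum $\fC_{\lambda,c+1/2}$ lies in the closure of $\fC_{\lambda,c}$.
\end{lemma}

\begin{proof}
Take a $\bar k$-point as in (\ref{standard}), with $\lambda_i=c$ and $\lambda_j=c+1$. Over the perfection $R$ of $\bar k[s]_{(s)}$, keep $L,L_+,L'$ constant and put
$$L'_+=L'+W(R)p^{c-1}w,\qquad w=[s]e_i+pe_j.$$
At $s=0$ this is the given quadruple. At the generic point, replacing $e_i$ by $w$ gives the form (\ref{standard}) with equal indices, and $h=c$. The pairs $(L_+,L'_+)$ and $(L^\dagger,L'^\dagger)$ both have constant relative position $\lambda$, and so have adapted bases over the local ring $R$. Therefore the given $\theta$ extends over $R$.
\end{proof}

\subsection{A single stratum}

\begin{proposition}\label{stratum}
Each non-empty $\fC_{\lambda,h}$ is irreducible. Its dimension is $0$ if $h\in\ZZ$, and $-1$ otherwise. Its Chow group is generated over $\QQ[\ell,\ell']$ by the fundamental class.
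\end{proposition}

\begin{proof}
\emph{A presentation.} Let $\mathbf M=(M,M_+,M',M'_+,a,b)$ be the truncation of the quadruple (\ref{standard}); up to isomorphism it depends only on $(\lambda,h)$. Let $\Gamma=\Aut(\mathbf M)$, and let $\Omega$ be the scheme of those $\theta$ which make $\mathbf M$ a point of $\fI_k$. Both are perfections of $k$-schemes of finite type. We claim that
\begin{equation}\label{presentation}
\fC_{\lambda,h}^{\rm perf}=[\Omega/\Gamma].
\end{equation}
We must show that every family in the stratum, with $\theta$ forgotten, is \'etale locally isomorphic to $\mathbf M$. Choose locally a basis adapted to $(L,L')$. Then $(L_+,L'_+)$ is a map to the perfection of $\mathbb P(p^{-1}L/L)\times\mathbb P(p^{-1}L'/L')$. By Lemma \ref{normalform} it lands in one orbit of $\Aut(L,L')$. An orbit map of a perfect algebraic group has sections \'etale locally \cite[Appendix A]{Zh}, and the claim follows.

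The scheme $\Omega$ is a trivial torsor under the unit group of $\End(M,M')$. It is therefore open in a perfect affine space. In particular the stratum is irreducible.

\emph{The dimension.} The basis $(e_r)$ splits $\mathbf M$ into summands $\mathbf M_r$ of rank one. Let $x_r\in\ZZ^4$ be the exponents of $p$ with which $e_r$ occurs in $(L,L_+,L',L'_+)$. Fix $r,s$ and put $y=x_s-x_r$, so that $y_1=0$. The morphisms $\mathbf M_r\to\mathbf M_s$ are the scalars of valuation at least $\max y$, modulo those of valuation at least $m+\max(0,y_2)$. The corresponding module of morphisms for the pair $(M,M')$ has length $m-\max(0,y_3)$. The dimension of a unit group is the length of the ring. Adding the terms $(r,s)$ and $(s,r)$, we get
$$\dim\Omega-\dim\Gamma=\sum_{r<s}\bigl(\max y-\min y-|y_2|-|y_3|\bigr).$$
A pair disjoint from $\{i,j\}$ contributes $0$. For $r\notin\{i,j\}$ put $\epsilon=\lambda_i-\lambda_r$.
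\begin{itemize}
\item If $i=j$, the pair $(r,i)$ has $y=(0,-1,\epsilon,\epsilon-1)$ and contributes $0$.
\item If $i\ne j$, the pairs $(r,i)$ and $(r,j)$ have $y=(0,-1,\epsilon,\epsilon)$ and $y=(0,0,\epsilon+1,\epsilon)$. They contribute $0$ and $0$ if $\epsilon\ge0$, and $-1$ and $1$ if $\epsilon<0$. The remaining pair $(i,j)$ has $y=(0,1,1,0)$ and contributes $-1$.
\end{itemize}
This gives the stated dimensions.

\emph{Generators for the Chow group.} The $\mathbf M_r$ have local endomorphism rings, and $\mathbf M_r\simeq\mathbf M_s$ exactly when $x_r=x_s$. So $\Gamma$ is an extension of a product of general linear groups, one for each isomorphism class of summands, by a split unipotent group. The standard representations of the factors give the following vector bundles on (\ref{presentation}): a bundle $\mathcal E_c$, possibly zero, for the summands with $r\notin\{i,j\}$ and $\lambda_r=c$; the line bundle $\cL$ for $\mathbf M_i$; and the line bundle $\cL'$ for $\mathbf M_j$.

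Let $V$ be a scheme, open in a vector bundle over the stratum, which computes its Chow groups in a given range. Over $V^{\rm perf}$ we have a $\Gamma$-torsor, which is a tower of frame bundles of the vector bundles just listed, followed by torsors under the additive group. The tower descends to schemes of finite type after replacing $V$, and each successive stage, by a finite universally homeomorphic cover. Such replacements do not change rational Chow groups. Passing to a frame bundle divides the Chow group by the images of the Chern classes of positive degree. Passing to an additive torsor does not change it. The top of the tower is, after perfection, open in a vector bundle over $\Omega$, so its Chow group is spanned by its fundamental class. By induction on codimension, $\CH(V)$ is generated by $[V]$ over the Chern classes of the $\mathcal E_c$, $\cL$ and $\cL'$.

\emph{Elimination of the $\mathcal E_c$.} Filter $L/pL$ by the images of the $L\cap p^{-c}L'$, and let $\gr_c(L,L')$ be the graded pieces. Define $\gr_c(L_+,L'_+)$ in the same way. They come from modules over $\End(\mathbf M)$, whose composition factors can be read off from (\ref{standard}). In the Grothendieck group of vector bundles, each of the two is $\mathcal E_c$ plus an integral combination of $\cL$ and $\cL'$. On the other hand, $\theta$ gives
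$$\gr_c(L_+,L'_+)\simeq\sigma^*\gr_{-c}(L,L')^\vee.$$
Hence, for $s\ge1$ and modulo the span of $\ell^s$ and $\ell'^s$,
$$\ch_s(\mathcal E_c)\equiv(-p)^s\ch_s(\mathcal E_{-c})\equiv p^{2s}\ch_s(\mathcal E_c).$$
Since $p^{2s}\ne1$, the Chern classes of $\mathcal E_c$ act as polynomials in $\ell$ and $\ell'$.
\end{proof}

Let $C_{\lambda,h}\subset I_k$ be the preimage of $\fC_{\lambda,h}$. The map $S\to\fB_m$ has relative dimension $d$, so $C_{\lambda,h}$ has pure dimension $d$ if $h\in\ZZ$, and $d-1$ otherwise. In particular,
\begin{equation}\label{dimension}
\dim I_k^{\le\lambda}=d.
\end{equation}

\subsection{The result}

\begin{theorem}\label{generation}
The group $\CH(\fI_k^{\le\lambda})$ is generated over $\QQ[\ell,\ell']$ by the classes of the closures of the $\fC_{\nu,c}$ with $\nu\le\lambda$ and $c\in\ZZ$. These closures are the irreducible components of $\fI_k^{\le\lambda}$.
\end{theorem}

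\begin{proof}
The second assertion follows from Lemma \ref{closure} and Proposition \ref{stratum}. For the first, the localization sequence and induction on $\lambda$ reduce us to the open part $\fI_k^\lambda$. Let $\mathfrak D_c$ be the closure of $\fC_{\lambda,c}$ in $\fI_k^\lambda$. By localization and Proposition \ref{stratum}, the module $\CH(\fI_k^\lambda)$ is generated by the $[\mathfrak D_c]$ and the $[\fC_{\lambda,c+1/2}]$. It remains to eliminate the latter.

The loci $h\le c-1$ and $h\ge c+1$ are open, so $|h-c|\le\frac12$ on $\mathfrak D_c$. By (\ref{nonvanishing}), the zero loci of $u_c$ and $u'_c$ on $\mathfrak D_c$ are its intersections with $\fC_{\lambda,c+1/2}$ and $\fC_{\lambda,c-1/2}$, respectively. These two strata are irreducible of dimension $-1$, or empty. Suitable $p$-power powers of $\cL_c,u_c,u'_c$ descend from the perfection. Taking the divisor of $u_c/u'_c$, we obtain
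$$(\ell-\ell')\cap[\mathfrak D_c]=\alpha_c[\fC_{\lambda,c+1/2}]-\beta_c[\fC_{\lambda,c-1/2}]$$
with rational $\alpha_c,\beta_c\ge0$. By Lemma \ref{closure}, $\alpha_c>0$ whenever $\fC_{\lambda,c+1/2}$ is non-empty. The strata are empty for $c\ll0$. Increasing induction on $c$ now shows that each $[\fC_{\lambda,c+1/2}]$ lies in the submodule generated by the $[\mathfrak D_{c'}]$.
\end{proof}

\section{Cycles of top dimension}\label{sectop}

\subsection{Split isogenies}\label{sssplit}
Let $X_1$ be the Lubin--Tate group of $F$ over $\breve O$, with a principal polarization, and let $X_0$ be the same group with the conjugate action. They have signatures $(1,0)$ and $(0,1)$. The unitary group $\mathrm U_r(\QQ_p)$ of the standard hermitian form acts on $X_0^r$ by quasi-isogenies, and all types of length $r$ occur. Consider
\begin{align}
X&=(F/O)\times(F/O)^\vee\times X_0^{n-2},&\varphi&=(p^e,p^{-e},g),\label{splitone}\\
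X&=X_1\times X_0^{n-1},&\varphi&=(1,g),\label{splittwo}
\end{align}
with $e\in\ZZ$ and $g$ unitary. These are $\breve O$-points of $\fI$ whose generic and special points have the same type. The lines $\cL$ and $\cL'$ come from the multiplicative factor in (\ref{splitone}), and from $X_1$ in (\ref{splittwo}). So the index is $\pm e$ in the first case, with a fixed sign, and $0$ in the second.

Let $c$ be an entry of $\lambda$. By choosing $e$ and $g$ we find such a point whose special fiber lies in $\fC_{\lambda,c}$. It has the form (\ref{splitone}) if $c\ne0$, and (\ref{splittwo}) if $c=0$.

\begin{lemma}\label{supports}
The generic fiber is dense in $I^{\le\lambda}$. The map $Y_t\times_SY_{t'}\to I^{\le\omega_t+\omega_{t'}}$ is surjective.
\end{lemma}

\begin{proof}
The closure of $\fI_F^\nu$ has a special fiber of pure dimension $0$, contained in $\fI_k^{\le\nu}$. By the examples above it meets each non-empty $\fC_{\nu,c}$ with $c\in\ZZ$. This stratum is open in $\fI_k^{\le\nu}$ and irreducible of dimension $0$, so it lies in the closure. By Lemma \ref{closure}, so do the other strata of type $\nu$. Smooth pull-back gives the first assertion.

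The map in the second assertion is proper, so it suffices to treat the generic fiber. Let $\Lambda,\Lambda''$ be self-dual hermitian lattices in relative position $\nu\le\omega_t+\omega_{t'}$. Suppose that $\nu$ has $r$ entries $2$ and $s$ entries $1$. Then $2r\le\min(t,t')$ and $4r+2s\le t+t'$. Choose even integers $u,u'$ with
$$2r\le u\le t,\qquad 2r\le u'\le t',\qquad u+u'=4r+2s.$$
In a Witt basis adapted to $\Lambda$ and $\Lambda''$, the coweight $\nu$ is the sum of Weyl conjugates of $\omega_u$ and $\omega_{u'}$. This gives a self-dual lattice $\Lambda'$ in these relative positions to $\Lambda$ and $\Lambda''$. In the same basis one finds a vertex lattice of type $t$ in $\Lambda\cap\Lambda'$, and one of type $t'$ in $\Lambda'\cap\Lambda''$.
\end{proof}

\subsection{The algebra of components}
Let $\cA$ be the span of the cycles $[\overline{C_{\lambda,c}}]$, over all $\lambda$ and all $c\in\ZZ$. By (\ref{dimension}), the Chow group in dimension $d$ is free on the irreducible components. So an identity in $\cA$ holds in the Chow group of any $I_k^{\le\lambda}$ which supports both sides. By Theorem \ref{generation}, $\cA$ is the space of all local classes of dimension $d$ on the special fiber. By Lemma \ref{productlocal} it is an algebra.

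\begin{proposition}\label{topcommutative}
The algebra $\cA$ is commutative.
\end{proposition}

\begin{proof}
Transposition reverses products. It interchanges $(L,L_+)$ and $(L',L'_+)$, and so carries $C_{\lambda,c}$ to $C_{\lambda,-c}$. Thus it fixes every element of the span $\cA_0$ of the $[\overline{C_{\lambda,0}}]$. We first show that $\cA_0$ is a subalgebra; it is then commutative.

The signature forces the $p$-rank of a point of $S_k$ to be $0$ or $2$. Call the locus of $p$-rank $2$ \emph{ordinary}. It is open and stable under isogeny. On it, the \'etale Tate module is free of rank one over $O$. Let $e(\varphi)\in\ZZ$ be the valuation of the map which $\varphi$ induces on these modules. This function is additive under composition. It is determined by the \'etale rank of $D$, and so is a locally constant function on the ordinary locus of $\fI_k$.

As $\fC_{\lambda,c}$ is irreducible, $e$ is constant on its ordinary part. If $c\ne0$, that part is dense and $e=\pm c$ on it, by (\ref{splitone}). If $c=0$, then $e=0$ on the ordinary part of $C_{\lambda,0}$, because transposition preserves this stratum and changes the sign of $e$. Hence $\cA_0$ consists exactly of the elements of $\cA$ whose restriction to the ordinary locus is supported on $e=0$. This condition is stable under products.

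Next, let $\mathrm{Fr}:A\to A^{(p^2)}$ be the Frobenius isogeny. With the sign for which $\pm p\equiv1\pmod4$, the quasi-isogeny $\pm p^{-1}\mathrm{Fr}$ is a section of $p_1:I_{1,k}\to S_k$. The section is defined on $\fB_{m,k}$, so its class $\Phi$ belongs to $\cA$. On its ordinary part $e=-1$.

The $p^2$-Frobenius of $S_k$ is finite, flat and radicial of degree $p^{2d}$. This gives $\Phi*{}^t\Phi=p^{2d}$, where ${}^t\Phi$ is the transpose. For $C\in\cA$, the cycle ${}^t\Phi*C*\Phi$ is the push-forward of $C$ under $\varphi\mapsto\mathrm{Fr}\circ\varphi\circ\mathrm{Fr}^{-1}=\varphi^{(p^2)}$. That map is the $p^2$-Frobenius of $I_{N,k}$, so
$${}^t\Phi*C*\Phi=p^{2d}C.$$
Thus $\Phi$ is central and invertible in $\cA$. By the characterization of $\cA_0$ above, each $[\overline{C_{\lambda,c}}]$ is a power of $\Phi$ times an element of $\cA_0$. Hence $\cA=\cA_0[\Phi^{\pm1}]$ is commutative.
\end{proof}

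\begin{example}
Let $n=3$ and $\lambda=(1,0,-1)$. There are three strata of dimension $2$, with $h=0,\pm1$, and two of dimension $1$, with $h=\pm\frac12$. An ordinary isogeny with $e=0$ has at least two zeros in its type, so $C_{\lambda,0}$ is entirely supersingular. Such components were found in \cite{BW}. They are the reason why the proposition cannot be proved by restriction to the ordinary locus alone.
\end{example}

\part{Applications}

\section{Hecke operators on Shimura varieties}

\subsection{Commutativity of local classes}
Regard $\ell\cap[S_k]$ as a class on the identity correspondence $I_k^{\le0}=S_k$, and denote it again by $\ell$. For a class $z$ on the special fiber we have $\ell*z=\ell\cap z$ and $z*\ell=\ell'\cap z$.

\begin{lemma}\label{hodge}
For every $T\in\CH(I^{\le\lambda})$ we have $\ell*\bar T=\bar T*\ell$ in $\CH(I_k^{\le\lambda})$.
\end{lemma}

\begin{proof}
The line bundles $\cL$ and $\cL'$ are defined on all of $I^{\le\lambda}$, and the differential of $\varphi$ identifies them over $F$. Hence $(\ell-\ell')\cap T=\iota_*w$ for some $w$. Now apply $\iota^!$ and use $\iota^!\iota_*=0$.
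\end{proof}

\begin{theorem}\label{localcommute}
Let $\alpha$ and $\alpha'$ be local classes on $I^{\le\lambda}$ and $I^{\le\lambda'}$. Then $\alpha*\alpha'=\alpha'*\alpha$ in $\CH(I^{\le\lambda+\lambda'})$.
\end{theorem}

\begin{proof}
Write $\alpha=T+\iota_*z$ and $\alpha'=T'+\iota_*z'$ as in (\ref{decomposition}). By (\ref{vertical}),
$$\alpha*\alpha'=T*T'+\iota_*(\bar T*z'+z*\bar T').$$
The class $T*T'$ has relative dimension $d$ over $O$. A cycle of this relative dimension in the special fiber would have dimension $d+1$ over $k$, and by (\ref{dimension}) there is none. So $T*T'$ is determined by its generic fiber. There the product is the convolution in $\mathcal H$, which is commutative. Thus $T*T'=T'*T$.

By Theorem \ref{generation}, the class $z'$ is a sum of terms $\ell^r*C*\ell^s$ with $C\in\cA$ supported on $I_k^{\le\lambda'}$. The cycle $\bar T$ lies in $\cA$. It commutes with $C$ by Proposition \ref{topcommutative}, and with $\ell$ by Lemma \ref{hodge}. Neither identity enlarges supports, so $\bar T*z'=z'*\bar T$ in $\CH(I_k^{\le\lambda+\lambda'})$. In the same way $z*\bar T'=\bar T'*z$.
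\end{proof}

\begin{corollary}\label{global}
We have $\cK_t*\cK_{t'}=\cK_{t'}*\cK_t$ in $G(I^{\le\omega_t+\omega_{t'}})$. Hence $\phi_t\mapsto\cK_t$ extends to a homomorphism of algebras $\mathcal H\to\varinjlim_NG(I_N)$, and $\mathcal H$ acts on $K_0(S)\otimes\QQ$. Under $v$, the restriction of this homomorphism to the generic fiber gives the classical Hecke correspondences.
\end{corollary}

\begin{proof}
The first assertion follows from Proposition \ref{kernellocal}, Theorem \ref{localcommute}, formula (\ref{multiplicative}) and the bijectivity of $v$. The second follows because $\mathcal H$ is the polynomial algebra on the $\phi_t$. Over $F$, the class $v(\cK_t)$ is the push-forward of $[Y_t]$. Its multiplicity at a pair of self-dual lattices is the number of vertex lattices of type $t$ contained in both, which is the value of $\phi_t$.
\end{proof}

\section{Hecke operators on Rapoport--Zink spaces}

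\subsection{Uniformization}
Choose a supersingular point of $S(\bar k)$, for example a product of elliptic curves with complex multiplication by $O_E$. The framing object is unique up to quasi-isogeny, so we may take it to be the $p$-divisible group of this point. The uniformization maps $u:\cN\to S_{\breve O}$ and $\cN^{[t]}\to Q_{t,\breve O}$ of \cite[Chapter 6]{RZ} are formally \'etale, by the Serre--Tate theorem, and in particular flat. The descriptions by subgroups in \S\ref{ssmodels} give
\begin{equation}\label{cartesian}
\cN^{[0,t]}=\cN\times_SP_t=P_t\times_{Q_t}\cN^{[t]}.
\end{equation}

Put $\mathcal I^{\le\lambda}=\cN\times_{S,p_1}I^{\le\lambda}$. Composing the framing with $\varphi$ gives a second projective map $p_2:\mathcal I^{\le\lambda}\to\cN$, which is the base change of $p_2:I^{\le\lambda}\to S$. Write $\mathcal I^{\le\lambda}(Z)=p_2p_1^{-1}(Z)$. A coherent sheaf $\cK$ on $I^{\le\lambda}$ defines an operator
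$$\TT_{\cK}:K^Z(\cN)\to K^{\mathcal I^{\le\lambda}(Z)}(\cN),\qquad
[\mathcal F]\mapsto\sum_{r,s}(-1)^{r+s}\bigl[R^rp_{2*}\Tor_s^{\cN}(\mathcal F,u^*\cK)\bigr].$$
The sum is finite, since $\cN$ is regular of dimension $n$ and the fibers of $p_2$ have bounded dimension. As $u$ is flat, $\TT_\cK$ is additive in exact sequences in $\cK$. It is therefore defined for every class in $G(I^{\le\lambda})$.

\subsection{The commutativity conjecture}

\begin{theorem}\label{RZtheorem}
Let $\lambda=\omega_t+\omega_{t'}$. Both $\cT_t\cT_{t'}(Z)$ and $\cT_{t'}\cT_t(Z)$ have the same support as $\mathcal I^{\le\lambda}(Z)$, and
$$\TT_t\TT_{t'}=\TT_{t'}\TT_t:K^Z(\cN)\longrightarrow K^{\mathcal I^{\le\lambda}(Z)}(\cN).$$
\end{theorem}

\begin{proof}
By (\ref{cartesian}), the support of $\cT_{t'}\cT_t(Z)$ is the image of $Z$ under the base change to $\cN$ of the correspondence $Y_t\times_SY_{t'}$. By Lemma \ref{supports}, this correspondence is projective and surjective over $I^{\le\lambda}$, up to nilpotents. It remains so after base change to $\operatorname{Spec}R$, for any affine open $\operatorname{Spf}R\subset\cN$. The same holds with $t,t'$ interchanged, which proves the assertion on supports.

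Pull-back along a morphism to a regular target, defined by the alternating sum of Tor sheaves, commutes with projective push-forward; this is the projection formula. Apply it to $\pi_t^*\pi_{t*}$ in (\ref{atomic}), and use (\ref{cartesian}) and the flatness of $\cN^{[t]}\to Q_t$. We get $\TT_t=\TT_{\cK_t}$. Applying it over the middle copy of $\cN$ gives $\TT_{t'}\TT_t=\TT_{\cK_t*\cK_{t'}}$. The theorem now follows from Corollary \ref{global}.
\end{proof}

\begin{corollary}\label{RZaction}
For every closed formal subscheme $Z\subset\cN$, there is a unique action of $\mathcal H$ on $\varinjlim_\lambda K^{\mathcal I^{\le\lambda}(Z)}(\cN)$ in which $\phi_t$ acts by $\TT_t$.
\end{corollary}

\begin{remark}
The finitely many commutators of the kernels $\cK_t$ are torsion elements of integral Grothendieck groups which do not depend on $Z$. So on $K$-theory with integer coefficients, the commutators of the $\TT_t$ are killed by a positive integer depending only on $n$ and $p$. We do not know whether they vanish integrally.
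\end{remark}

\end{document}
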